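\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Fam}{\mathfrak{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

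\title{On the first moment of tensor square $L$-functions for $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq 3$. We average $L(s,\pi\times\pi)=L(s,\pi,\Sym^2)L(s,\pi,\wedge^2)$ over the cuspidal representations $\pi$ of $\GL(n)$ over $\Q$ that contain a prescribed supercuspidal type modulo an odd integer $q$. We obtain an asymptotic formula with a power saving as $q\to\infty$, for all $s$ with $\frac12\leq\mathrm{Re}\,s\leq 1$. Consequently, at any given point of the critical strip, the centre included, the symmetric and exterior square $L$-functions are simultaneously nonzero for infinitely many $\pi$. The proof integrates a mirabolic Eisenstein series against the automorphic kernel of the space of bilinear forms, and uses no Kloosterman sums.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{History}
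Fix $n$ and a point $s$ of the critical strip. Are there infinitely many cuspidal representations $\pi$ of $\GL(n)$ with $L(s,\pi,\Sym^2)\neq 0$? The usual way to answer such a question is to evaluate a moment. For $n=2$ this has been done in several families, for instance by Kohnen and Sengupta \cite{KS00}, Blomer \cite{Bl08} and Khan \cite{Kh10}.

In arbitrary rank, moments have been evaluated for $L(s,\pi\times\pi_0)$, where $\pi$ varies and the cuspidal or Eisenstein representation $\pi_0$ is fixed; see Tsuzuki \cite{Ts21}, Jana \cite{Ja20} and Jana--Nunes \cite{JN23}. Much less is known when both factors move. For $L(s,\pi\times\pi^\vee)$ there is the method of Zagier \cite{Za77} and Jacquet--Zagier \cite{JZ87}, who integrate the kernel of the trace formula for $\GL(2)$ against an Eisenstein series. It was developed for $\GL(n)$ by Yang \cite{Ya20}, and for the Lie algebra by Cheng \cite{Ch20}. Yang deduced that $L(\frac12,\pi\times\pi^\vee)\neq0$ for some $\pi$, provided that some field of degree $n$ has a zeta function which is nonzero at $\frac12$.

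For $n\geq3$ the adjoint representation is no longer a twist of the symmetric square, so these results say nothing about the question above. To our knowledge it has remained open for general $n$, and no moment of $L(s,\pi\times\pi)$ at the centre has been evaluated for any $n\geq 3$.

\paragraph{Goal of this article}
We evaluate the first moment of $L(s,\pi\times\pi)$ for every $n\geq3$, and answer the question affirmatively.

Let $q$ be odd, and let $P$ be a monic polynomial of degree $n$ which, modulo each prime $p\mid q$, is irreducible with nonzero trace. The companion matrix of $P$ defines a character of the principal congruence subgroup of level $q$. Let $\Fam(q,P)$ be the family of cuspidal $\pi$ which contain this character and are spherical at all the other places. Theorem \ref{thm:main} states that, for $\frac12\leq\sigma=\mathrm{Re}\,s\leq1$,
\[
 \sum_{\pi\in\Fam(q,P)} h(\nu_\pi)\,\frac{\Lambda(s,\pi\times\pi)}{R(\pi)}
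 =\frac n2\,q^{n^2}\left(\int h(\nu)\prod_{i,j}\Gamma_\R(s+\nu_i+\nu_j)\dd\mu(\nu)+O\big(q^{-n\sigma/2+\eps}\big)\right).
\]
Here
\begin{itemize}
 \item $h$ is a symmetric Paley--Wiener function of the spectral parameter $\nu_\pi$;
 \item $R(\pi)^{-1}$ is the harmonic weight, $R(\pi)$ being the residue at $s=1$ of $\Lambda(s,\pi\times\pi^\vee)$ with the factors at $q$ removed;
 \item $\mu$ is the Whittaker--Plancherel measure.
\end{itemize}
The formula is uniform in $q$ and $P$, so it covers prime level and the depth aspect at once. Corollary \ref{cor:nonvanishing} deduces simultaneous non-vanishing of the symmetric and exterior squares in each family with $q$ large.

We modify the Jacquet--Zagier integral by restricting the kernel to the graph of the outer automorphism $\theta$, instead of the diagonal. Every cuspidal $\pi$, selfdual or not, then contributes a Rankin--Selberg integral for $\pi\times\pi$, while the geometric side is a sum over rational bilinear forms. Three points have to be settled.
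\begin{enumerate}
 \item The local weights are twisted pairings, which have no reason to be positive. We make them constant by translating the test function by a unipotent matrix $u_0$ that links the companion matrices of $P(X)$ and $(-1)^nP(-X)$.
 \item The bilinear form attached to $u_0$ has regular unipotent asymmetry, up to sign. For large $q$ the same holds for every rational form that contributes. Each of them therefore determines a unique flag, and the integral unfolds to the Borel subgroup.
 \item After unfolding, the vectors on one line give the main term. The rest of the Eisenstein series is small because the Schwartz function oscillates along that line.
\end{enumerate}

Our method does not give non-vanishing for a positive proportion of the family, and we do not remove the harmonic weight. See Remark \ref{rem:limits}.

\paragraph{Structure of this article}
Notations are fixed in \S\ref{sec:notations}. In \S\ref{sec:local} we recall what is needed at the real place and construct the ramified test functions. The twisted integral is identified with the moment in \S\ref{sec:spectral}, and unfolded in \S\ref{sec:geometric}. The asymptotic formula and its corollary are proved in \S\ref{sec:moment}.

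\section{Notations and conventions}\label{sec:notations}

\paragraph{Groups}
Throughout, $n\geq3$, $G=\GL(n)$ over $\Q$, and
\[ D:=n(n-1)/2,\qquad \rho:=\lfloor n/2\rfloor. \]
Let $B=TN$ be the upper triangular Borel subgroup. The group $G$ acts on row vectors, and $H$ denotes the stabilizer of $e_n=(0,\dots,0,1)$. Put $K_p=G(\Z_p)$ and $K=\Or(n)\times\prod_pK_p$. A subscript $q$ denotes the product over the primes dividing $q$. We set $K(q)=1+qM_n(\Z_q)\subset K_q$.

Let $Z_+\subset G(\R)$ be the group of positive scalars, and $A\subset G(\R)$ the group of positive diagonal matrices of determinant $1$. For $a\in A$ we always write
\[ y_i=a_i/a_{i+1},\qquad y=(y_1,\dots,y_{n-1}),\qquad \delta(a)=\prod_{i<j}a_i/a_j . \]
Let $\psi=\prod_v\psi_v$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. For $u\in N$, write $u_i:=u_{i,i+1}$ ($1\le i<n$) and $\psi(u):=\psi(\sum_iu_i)$.

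\paragraph{Bilinear forms}
Let $w$ be the antidiagonal matrix with $w_{i,n+1-i}=(-1)^i$. Define the involution $\theta(g)=w\,{}^tg^{-1}w^{-1}$. Its differential, also denoted by $\theta$, is
\[ (\theta X)_{ij}=(-1)^{i+j+1}X_{n+1-j,\,n+1-i}. \]
The involution preserves $B$, $T$, $N$, $A$, $K$, $K(q)$ and the form $\tr(XY)$. We have $\theta(u)_i=u_{n-i}$ on $N$, hence $\psi(\theta(u))=\psi(u)$, and $\theta(t)_i=t_{n+1-i}^{-1}$ on $T$.

Under $\gamma\mapsto\gamma w$, the action $\gamma\mapsto x^{-1}\gamma\theta(x)$ becomes congruence of bilinear forms. Up to the sign $(-1)^{n+1}$, the asymmetry of the form $\gamma w$ is the norm
\[ \Nm\gamma:=\gamma\,\theta(\gamma). \]
It satisfies $\Nm(x^{-1}\gamma\theta(x))=x^{-1}(\Nm\gamma)x$, and $\Nm(z\gamma)=\Nm\gamma$ for central $z$.

\paragraph{Measures}
The groups $K_p$, $\Or(n)$, $N(\Z_p)$ and the quotient $[N]=N(\Q)\backslash N(\A)$ have volume $1$. On $Z_+$ we use $\mathrm{d}\lambda/\lambda$. On $Z_+\backslash G(\R)$ we use $\delta(a)^{-1}\dd u\dd a\dd k$, where $\mathrm{d}a$ is the multiple of $\prod_i \mathrm{d}y_i/y_i$ fixed in \S\ref{sec:real}. The group $T(\Q)$ acts transitively on $T(\A_{\mathrm{fin}})/T(\widehat\Z)$ with stabilizer of order $2^n$. Hence
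\begin{equation}\label{eq:iwasawa}
 \int_{Z_+B(\Q)\backslash G(\A)}\Psi(x)\dd x=2^{-n}\int_K\int_A\int_{[N]}\Psi(\xi ak)\,\delta(a)^{-1}\dd\xi\dd a\dd k .
\end{equation}

\paragraph{$L$-functions}
Cuspidal representations are unitary and trivial on $Z_+$. We write $L$ for the product over the finite places and $\Lambda$ for the product over all places, with no power of the conductor inserted. A superscript $(q)$ means that the factors at $p\mid q$ are omitted. Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and
\[ L(1,\pi,\Ad):=\Res_{s=1}L(s,\pi\times\pi^\vee),\qquad R(\pi):=\Res_{s=1}\Lambda^{(q)}(s,\pi\times\pi^\vee). \]
We write $\sigma=\mathrm{Re}\,s$. The positive numbers $\eps$ and $\kappa$ are arbitrarily small and arbitrarily large, respectively, and may change from line to line. Implied constants depend only on $n$, $\eps$, $\kappa$ and the archimedean test function.

\section{Local preliminaries}\label{sec:local}

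\subsection{The real place}\label{sec:real}
Spectral parameters are vectors $\nu\in\C^n$ with $\sum\nu_i=0$, taken up to permutation. Fix a bi-$\Or(n)$-invariant function $f_\infty\in C_c^\infty(Z_+\backslash G(\R))$, and let $h(\nu)$ be its eigenvalue on a spherical vector of parameter $\nu$. The functions $h$ so obtained are exactly the symmetric Paley--Wiener functions.

Let $W_\nu$ be the completed spherical $\psi_\infty$-Whittaker function, as in \cite{St02}. It is symmetric in $\nu$, and for $a\in A$ it satisfies $\overline{W_\nu(a)}=W_{\bar\nu}(a)$ and $W_\nu(\theta a)=W_{-\nu}(a)$. If $\nu$ is the parameter of a generic unitary representation, then $|\mathrm{Re}\,\nu_i|<\frac12$ and $-\bar\nu$ is a permutation of $\nu$. In that case
\begin{equation}\label{eq:Wtheta}
 \overline{W_\nu(\theta a)}=W_\nu(a).
\end{equation}

We use two known results. The first is Stade's formula \cite{St02}. For a suitable normalization of $\mathrm{d}a$, which we adopt,
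\begin{equation}\label{eq:stade}
 \Gamma_\R(ns)\int_AW_\nu(a)W_{\nu'}(a)\,a_n^{-ns}\delta(a)^{-1}\dd a=\prod_{i,j}\Gamma_\R(s+\nu_i+\nu'_j).
\end{equation}
The integral converges absolutely for $\sigma>0$ if $\nu,\nu'$ are imaginary, and for $\sigma\geq1$ if they are generic unitary.

The second is the spherical Whittaker--Plancherel theorem (\cite[Chapter 15]{Wa92}, \cite{GK12}). Applied to the kernel of convolution by $f_\infty$, it reads
\begin{equation}\label{eq:plancherel}
 \int_{N(\R)}f_\infty(x^{-1}ux')\psi_\infty(u)\dd u=\int h(\nu)W_\nu(x)\overline{W_\nu(x')}\dd\mu(\nu).
\end{equation}
Here $\nu$ runs over the imaginary parameters, and $\mathrm{d}\mu(\nu)$ is a positive constant, depending only on $n$, times $\prod_{i<j}|\Gamma(\frac{\nu_i-\nu_j}2)|^{-2}|\mathrm{d}\nu|$.

For $b\in A$ and $\eta\in\R^{n-1}$, set
\[ \mathcal F(b;\eta):=\int_{N(\R)}f_\infty(ub)\,\psi_\infty\Big(\sum_i\eta_iu_i\Big)\dd u . \]
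This function is compactly supported in $b$ and rapidly decreasing in $\eta$. Conjugating by diagonal sign matrices shows that it is even in each $\eta_i$. Note that if $a^{-1}\theta(a)$ stays in a compact set, then $a_ia_{n+1-i}\asymp1$, so that
\begin{equation}\label{eq:balanced}
 y_i\asymp y_{n-i},\qquad a_n^{-2}\asymp y_1\cdots y_{n-1}.
\end{equation}

\begin{lemma}\label{lem:real}
For $\sigma>0$ we have
\[ \Gamma_\R(ns)\int_A\mathcal F(a^{-1}\theta(a);y)\,a_n^{-ns}\dd a=\mathcal M_\infty(s):=\int h(\nu)\prod_{i,j}\Gamma_\R(s+\nu_i+\nu_j)\dd\mu(\nu), \]
and the measure $\prod_{i,j}\Gamma_\R(s+\nu_i+\nu_j)\dd\mu(\nu)$ has polynomial growth.
\end{lemma}
\begin{proof}
Take $x=a$ and $x'=\theta(a)$ in \eqref{eq:plancherel}, and replace $u$ by $aua^{-1}$. By \eqref{eq:Wtheta},
\[ \delta(a)\,\mathcal F(a^{-1}\theta(a);y)=\int h(\nu)W_\nu(a)^2\dd\mu(\nu). \]
Now integrate over $a$ and use \eqref{eq:stade}. With absolute values inside, the same formula gives $\prod_{i,j}\Gamma_\R(\sigma+\nu_i-\nu_j)$. By Stirling's formula, the product of this function with the density of $\mu$ grows polynomially. This justifies the interchange and proves the last assertion.
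\end{proof}

\subsection{Supercuspidal types}
\begin{definition}
An \emph{admissible pair} $(q,P)$ consists of an odd integer $q\geq3$ and a polynomial $P=X^n+c_1X^{n-1}+\dots+c_n\in\Z[X]$ such that, for every prime $p\mid q$,
\begin{itemize}
 \item $P$ is irreducible modulo $p$;
 \item $p\nmid c_1$.
\end{itemize}
Put $P^-(X)=(-1)^nP(-X)$. The pair $(q,P^-)$ is also admissible.
\end{definition}

Fix an admissible pair. Call a matrix \emph{Hessenberg} if its subdiagonal entries are $1$ and all the entries below them vanish. Let $\tau$ be the companion matrix of $P$: it is Hessenberg, its last column is ${}^t(-c_n,\dots,-c_1)$, and its remaining entries on or above the diagonal are zero. Let $\tau^-$ be the companion matrix of $P^-$.

For any matrix $Y$, let $C(Y)$ be the matrix whose $i$-th row is $e_nY^{n-i}$. The following facts hold over any commutative ring.
\begin{itemize}
 \item If $Y$ is Hessenberg, then $C(Y)\in N$, and $C(Y)YC(Y)^{-1}$ depends only on the characteristic polynomial of $Y$.
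 \item If $k\in H$, then $C(kYk^{-1})=C(Y)k^{-1}$.
\end{itemize}

Every $Y\in M_n(\Z_q)$ defines a character of $K(q)$, trivial on $K(q^2)$, by
\[ \chi_Y(1+qX)=\psi_q\big(\tr(YX)/q\big). \]
Put
\[ a_0=\diag(q^{-2(n-1)},\dots,q^{-2},1)\in G(\Q_q),\qquad \psi_0(u)=\psi_q(a_0ua_0^{-1})=\psi_q\Big(q^{-2}\sum_iu_i\Big). \]
Then $\chi_\tau=\psi_0$ on $N\cap K(q)$. Let $\mathbf e$ be the function on $G(\Q_q)$ equal to $[K_q:K(q)]\,\overline{\chi_\tau}$ on $K(q)$ and to zero elsewhere. It acts as the projector onto the $\chi_\tau$-eigenspace.

Types of this kind go back to Howe \cite{Ho77}. Their Whittaker functions were studied by Paskunas and Stevens \cite{PS08}, and they are used as analytic test vectors by Hu and Nelson \cite{HN23}. We prove the properties that we need.

\begin{proposition}\label{prop:type}
At each $p\mid q$, the function $\mathbf e$ is cuspidal: $\int_{U(\Q_p)}\mathbf e(xux')\dd u=0$ for all $x,x'$ and every unipotent radical $U\neq1$. Moreover, let $\pi_q=\bigotimes_{p\mid q}\pi_p$ be irreducible and contain $\chi_\tau$. Then:
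\begin{enumerate}
 \item each $\pi_p$ is supercuspidal;
 \item $\pi_q$ determines $P$ modulo $q$, the representation $\pi_q^\vee$ contains $\chi_{\tau^-}$, and no $\pi_p$ is an unramified twist of $\pi_p^\vee$;
 \item the $\chi_\tau$-eigenspace is a line. A generator $W$ in the $\psi_q$-Whittaker model satisfies $W(a_0)\neq0$, and its restriction to $H$ is supported on $Na_0(H\cap K(q))$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work at one prime $p\mid q$. We may assume that $U$ is standard. If $xUx'$ meets $K(q)$, the Iwasawa decomposition of $x$ shows that the integral is a multiple of $\int_{U\cap K(q)}\overline{\chi_{k^{-1}\tau k}}$ for some $k\in K_p$. This vanishes unless $k^{-1}\tau k$ is block triangular modulo $p$, which is impossible since $P$ is irreducible. Thus $\mathbf e$ is cuspidal. It annihilates every properly induced representation, and (1) follows.

Suppose that $\pi_p$ contains $\chi_\tau$ and $\chi_Y$. By irreducibility, some $g$ intertwines the two characters. This means that $q^{-2}(Y-g\tau g^{-1})$ lies in the dual of the lattice $qM_n(\Z_p)\cap g\,qM_n(\Z_p)g^{-1}$. Equivalently, $Y+qM_n(\Z_p)$ meets $g(\tau+qM_n(\Z_p))g^{-1}$. Hence $Y$ has characteristic polynomial $P$ modulo $q$. Now $\pi_p^\vee$ contains $\chi_{-\tau}$, and $-\tau$ is conjugate to $\tau^-$ by a diagonal sign matrix. Since $p\nmid2c_1$, we have $P^-\not\equiv P\pmod p$. This proves (2).

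Let $W$ be an eigenvector and suppose that $W(ak)\neq0$, where $a\in T\cap H$ and $k\in K_p\cap H$. Put $Y=k\tau k^{-1}$. Computing $W(auk)$ in two ways gives $\psi_p(aua^{-1})=\chi_Y(u)$ for $u\in N\cap K(q)$. Taking elementary matrices for $u$, we find
\[ Y_{ji}\equiv0\quad(j>i+1),\qquad Y_{i+1,i}\equiv q^2a_i/a_{i+1}\pmod{q\Z_p}. \]
The entries $Y_{i+1,i}$ are units, because $Y$ is not block triangular modulo $p$. After moving a diagonal unit from $a$ into $k$, we may thus assume $a=a_0$. Then $Y$ is Hessenberg modulo $q$, so $k\equiv C(Y)^{-1}C(\tau)$ lies in $N$ modulo $q$. This gives the assertion on the support. Restriction to $H$ is injective on the Whittaker model of a supercuspidal representation \cite[\S5]{BZ76}. Hence $W$ is determined by $W(a_0)$, and (3) follows.
\end{proof}

\subsection{The ramified test functions}
The matrix $\theta\tau^-$ is Hessenberg with characteristic polynomial $P$. Therefore
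\[ u_0:=C(\tau)^{-1}C(\theta\tau^-)\in N(\Z)\qquad\text{satisfies}\qquad u_0^{-1}\tau u_0=\theta\tau^- . \]

\begin{lemma}\label{lem:u0}
All the superdiagonal entries of $\Nm u_0$ equal $2c_1$. In particular, they are units modulo $q$.
\end{lemma}
\begin{proof}
The diagonal of $\tau$ is $(0,\dots,0,-c_1)$, and that of $\theta\tau^-$ is $(-c_1,0,\dots,0)$. Comparing diagonal entries in $\tau u_0=u_0\cdot\theta\tau^-$ shows that every superdiagonal entry of $u_0$ is $c_1$. The same then holds for $\theta(u_0)$.
\end{proof}

Write $\tau-\tau^-=\beta e_n$, where $\beta$ is a column vector. Its last entry $\beta_n=-2c_1$ is a unit modulo $q$. Define
\begin{align*}
 f_q(g)&:=\overline{\psi_0(u_0)}\;\mathbf e(gu_0^{-1}), && g\in G(\Q_q),\\
 \Phi_q(e_n+qv)&:=\psi_q(-v\beta/q), && v\in\Z_q^n,
\end{align*}
and let $\Phi_q$ vanish outside $e_n+q\Z_q^n$. Thus $f_q$ is supported on $K(q)u_0$, and
\begin{equation}\label{eq:fN}
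 f_q(u)=[K_q:K(q)]\;\overline{\psi_0(u)},\qquad u\in(N\cap K(q))u_0 .
\end{equation}
For $k=1+qX\in K(q)$ we have
\[ \chi_\tau\big(u_0\theta(k)u_0^{-1}\big)=\chi_{\theta\tau^-}(\theta(k))=\chi_{\tau^-}(k),\qquad \chi_{\tau-\tau^-}(k)=\psi_q(e_nX\beta/q). \]
It follows that
\begin{equation}\label{eq:equivariance}
 f_q(k^{-1}g\,\theta(k))=\chi_{\tau-\tau^-}(k)f_q(g),\qquad \Phi_q(vk)=\overline{\chi_{\tau-\tau^-}(k)}\,\Phi_q(v).
\end{equation}

\begin{proposition}\label{prop:zeta}
Let $\pi_q$ and $W$ be as in Proposition \ref{prop:type}. Assume that the central character of $\pi_q$ is trivial at $q\in\Q_q^\times$. Put $\widetilde W(x)=\overline{\psi_0(u_0)W(\theta(x)u_0^{-1})}$. Then there is $c_W>0$ such that, for all $s$,
\[ \int_{N\backslash G}W(x)\widetilde W(x)\Phi_q(e_nx)|\det x|^s\dd x=\int_{N\backslash G}|W(x)|^2|\Phi_q(e_nx)|\,|\det x|^s\dd x=c_W\,q^{n(n-1)s}, \]
the groups being taken over $\Q_q$.
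\end{proposition}
\begin{proof}
The computation preceding \eqref{eq:equivariance} shows that $W\widetilde W$ transforms under $K(q)$ by $\chi_{\tau-\tau^-}$. Both integrands are therefore right $K(q)$-invariant. They are supported on $HK(q)$, hence on $Na_0K(q)$ by Proposition \ref{prop:type}. Since $\theta(a_0)=q^{2(n-1)}a_0$, we have
\[ \widetilde W(a_0)=\overline{\psi_0(u_0)W(a_0u_0^{-1})}=\overline{W(a_0)} . \]
Finally $|\det a_0|=q^{n(n-1)}$. We may thus take $c_W=\mathrm{vol}(N\backslash Na_0K(q))\,|W(a_0)|^2$.
\end{proof}

\section{The spectral side}\label{sec:spectral}

\subsection{The family and the twisted integral}
\begin{definition}
Let $\Fam(q,P)$ be the set of cuspidal representations $\pi$ of $G(\A)$ such that $\pi_q$ contains $\chi_\tau$, and $\pi_v$ is spherical at $v=\infty$ and at every prime not dividing $q$. Let $\nu_\pi$ be the parameter of $\pi_\infty$. The moment is
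\[ \mathcal M(s):=\sum_{\pi\in\Fam(q,P)}h(\nu_\pi)\,\frac{\Lambda(s,\pi\times\pi)}{R(\pi)} . \]
\end{definition}
By Proposition \ref{prop:type}, the local factors of $L(s,\pi\times\pi)$ at $p\mid q$ are equal to $1$.

Let $f$ be the product of $f_\infty$, $f_q$ and the characteristic functions of $K_p$ for $p\nmid q$. Let $\Phi$ be the product of $e^{-\pi\|v\|^2}$, $\Phi_q$ and the characteristic functions of $\Z_p^n$ for $p\nmid q$. Put
\begin{align*}
 K_f(x,x')&:=\sum_{\gamma\in G(\Q)}f(x^{-1}\gamma x'),\\
 E(x,s)&:=|\det x|^s\int_0^\infty\sum_{v\in\Q^n\smallsetminus\{0\}}\Phi(\lambda vx)\,\lambda^{ns}\frac{\mathrm{d}\lambda}\lambda ,
\end{align*}
where $\lambda$ acts at the real place. Both $\Phi$ and its Fourier transform vanish at $0$. By Poisson summation, the last integral converges for every $s$. It defines an entire function of $s$, of moderate growth in $x$ uniformly in vertical strips. We shall compute in two ways the integral
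\[ I(s):=\int_{Z_+G(\Q)\backslash G(\A)}K_f(x,\theta(x))\,E(x,s)\dd x . \]

\subsection{Spectral expansion}
\begin{proposition}\label{prop:spectral}
The integral $I(s)$ and the sum $\mathcal M(s)$ converge absolutely for all $s$, and
\[ I(s)=\frac1n\,q^{n(n-1)s-n^2}\mathcal M(s). \]
\end{proposition}
\begin{proof}
Since $f_q$ is cuspidal, convolution by $f$ has cuspidal image. For $\pi\in\Fam(q,P)$, let $\varphi_\pi\in\pi$ be a unit vector which is a $\chi_\tau$-eigenvector at $q$ and is spherical elsewhere. By Proposition \ref{prop:type} and multiplicity one,
\[ K_f(x,\theta(x))=\sum_{\pi\in\Fam(q,P)}h(\nu_\pi)\varphi_\pi(x)\widetilde\varphi_\pi(x),\qquad \widetilde\varphi_\pi(x):=\overline{\psi_0(u_0)\varphi_\pi(\theta(x)u_0^{-1})}, \]
where $u_0$ is placed in $G(\Q_q)$. As for any cuspidal kernel, the series converges absolutely in the space of rapidly decreasing functions. We may therefore integrate term by term.

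Let $W=\prod_vW_v$ be the Whittaker function of $\varphi_\pi$. Scale the factors so that $W_\infty=W_{\nu_\pi}$ and $W_p(1)=1$ for $p\nmid q$. The cusp form $\widetilde\varphi_\pi$ lies in $\bar\pi\circ\theta\simeq\pi$. Its $\bar\psi$-Whittaker function is the product of $\widetilde W_q$ and the functions $\overline{W_v\circ\theta}$ at the other places.

For $\sigma$ large, apply the Rankin--Selberg unfolding and the unramified computation \cite[\S\S2, 4]{JS81}. Use \eqref{eq:Wtheta} and \eqref{eq:stade} at the real place, and Proposition \ref{prop:zeta} at $q$. The hypothesis of that proposition holds because the central character of $\pi$ is trivial on $\Q^\times\R_{>0}$ and unramified outside $q$. We obtain
\begin{equation}\label{eq:RS}
 \int\varphi_\pi(x)\widetilde\varphi_\pi(x)E(x,s)\dd x=\tfrac12\,c_{W_q}\,q^{n(n-1)s}\Lambda(s,\pi\times\pi).
\end{equation}
This extends to all $s$ by analytic continuation.

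In the same way, the integral of $|\varphi_\pi|^2$ against the Eisenstein series attached to $|\Phi|$ is $\frac12c_{W_q}q^{n(n-1)s}\Lambda^{(q)}(s,\pi\times\pi^\vee)$. That Eisenstein series has residue $\frac1n\int_{\A^n}|\Phi|=\frac1nq^{-n}$ at $s=1$. Hence
\[ \tfrac12\,c_{W_q}\,q^{n(n-1)}R(\pi)=\tfrac1n\,q^{-n}. \]
Substituting this into \eqref{eq:RS} completes the proof.
\end{proof}

\section{The geometric side}\label{sec:geometric}
From now on $q$ is large in terms of the support of $f_\infty$, and $\frac12\leq\sigma\leq1$.

\subsection{Reduction to the Borel subgroup}
\begin{lemma}\label{lem:unipotent}
Let $\gamma\in G(\Q)$ and $x\in G(\A)$. If $f(x^{-1}\gamma\theta(x))\neq0$, then $\Nm\gamma$ is regular unipotent. Consequently
\[ K_f(x,\theta(x))=\sum_{g\in B(\Q)\backslash G(\Q)}K_B(gx),\qquad K_B(x):=\sum_{\gamma\in B(\Q)}f(x^{-1}\gamma\theta(x)). \]
\end{lemma}
\begin{proof}
We begin with an argument familiar from limit multiplicities, cf.\ \cite{Cl86}. The element $\Nm\gamma$ is conjugate into $K_p$ at every prime, and into a fixed compact set at the real place. Its characteristic polynomial thus has bounded integral coefficients. At $q$, a conjugate of $\Nm\gamma$ is congruent to $\Nm u_0$. The polynomial is therefore congruent to $(X-1)^n$ modulo $q$, hence equal to it. By Lemma \ref{lem:u0} we have $(\Nm\gamma-1)^{n-1}\neq0$, so $\Nm\gamma$ is regular.

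A regular unipotent element lies in a unique Borel subgroup. So there is a unique coset $B(\Q)g$ such that $\gamma'=g\gamma\theta(g)^{-1}$ has its norm in $B$. It remains to see that $\Nm\gamma'\in B$ if and only if $\gamma'\in B$. One direction is clear. Conversely, the automorphism $\Ad(\gamma')\circ\theta$ fixes $\Nm\gamma'$, and hence preserves $B$. Since $\theta(B)=B$, the element $\gamma'$ normalizes $B$.
\end{proof}

\begin{lemma}\label{lem:support}
Let $x=\xi ak$ with $\xi\in N(\A)$, $a\in A$ and $k\in K$. Suppose that $f(x^{-1}\gamma\theta(x))\neq0$ for some $\gamma\in B(\Q)$. Then:
\begin{enumerate}
 \item $\gamma=ud$, where $u\in N(\Q)$ and $d$ is a diagonal sign matrix with $d_i=d_{n+1-i}$;
 \item $a^{-1}\theta(a)$ lies in a fixed compact set, and all $y_i\geq c_0$, where $c_0>0$ depends only on $f_\infty$;
 \item $k_q\in N(\Z_q)\,t\,K(q)$ for some $t\in T(\Z_q)$ with $t_it_{n+1-i}\equiv d_i\pmod q$.
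\end{enumerate}
\end{lemma}
\begin{proof}
The element $\gamma_1=\xi^{-1}\gamma\theta(\xi)$ lies in $B(\Z_p)$ at every prime. So the diagonal $d$ of $\gamma$ consists of signs. As $\Nm\gamma$ is unipotent, $d\,\theta(d)=1$. This is (1).

The superdiagonal entries $r_i$ of $\Nm\gamma$ are nonzero by regularity. They are also those of $\Nm\gamma_1$, so they are integers. At the real place, $a^{-1}\gamma_1\theta(a)$ has determinant $\pm1$, and hence lies in a fixed compact set. Its diagonal is $d\,a^{-1}\theta(a)$, and its norm has superdiagonal entries $r_i/y_i$. This gives (2).

Finally, put $Y=\Nm\gamma_1-1$ and $Y_0=\Nm u_0-1$, and work modulo $q$. We have $k_qY_0^j=Y^jk_q$ for all $j$. By Lemma \ref{lem:u0}, the column space of $Y_0^j$ is spanned by the first $n-j$ basis vectors. It contains the column space of $Y^j$. Hence $k_q$ preserves the standard flag modulo $q$. If $t$ lifts its diagonal, then $t^{-1}d\,\theta(t)$ is congruent to the diagonal of $u_0$, which is (3).
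\end{proof}

Let $\mathcal T\subset T(\Z_q)$ be a set of representatives for the classes modulo $q$ satisfying $t_it_{n+1-i}\equiv\pm1$ for all $i$. Each $t\in\mathcal T$ determines a sign matrix $d=d(t)$. Since $q$ is odd, we can choose the representatives so that $t^{-1}d\,\theta(t)=1$ exactly, and so that $\mathcal T$ contains the $2^n$ sign matrices. We have
\begin{equation}\label{eq:countT}
 |\mathcal T|\ll q^{\rho+\eps}.
\end{equation}
Let $A^+\subset A$ be the set defined by Lemma \ref{lem:support} (2). We take the compact set there large enough to contain the support of $\mathcal F$ in its first variable. Put
\[ \mathcal K(x):=q^D[K_q:K(q)]^{-1}K_B(x). \]

\begin{lemma}\label{lem:decay}
Let $a\in A^+$, $t\in\mathcal T$ and $y^*=\max_iy_i$. If $y^*\geq q^{2+\eps}$, then $\mathcal K(\xi at)\ll(y^*)^{-\kappa}$.
\end{lemma}
\begin{proof}
Put $x=\xi at$. We may assume that $\xi$ is integral at the finite places and bounded at the real place. The contributing $\gamma$ are then integral matrices with entries $\ll(y^*)^{O(1)}$.

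Choose $j$ with $y_j=y^*$. Let $U=1+\mathfrak u$ be the unipotent radical of the standard parabolic subgroup of type $(j,n-j)$. Group the $\gamma$ into cosets $U(\Q)\gamma$. There are $\ll(y^*)^{O(1)}$ contributing cosets, and each gives a sum
\[ \sum_{X\in\mathfrak u(\Q)}f\big((1+\Ad(x^{-1})X)\,g\big),\qquad g\in\operatorname{supp}f . \]
Apply Poisson summation. The zero frequency vanishes because $f_q$ is cuspidal. The finite part of the summand is supported on $\mathfrak u(\widehat\Z)$, invariant under $q^2\mathfrak u(\widehat\Z)$, and bounded by $[K_q:K(q)]$. So the other frequencies lie in $q^{-2}\Z^{\dim\mathfrak u}$. At the real place, $\Ad(x^{-1})$ has operator norm $\ll1/y^*$ on $\mathfrak u$. Altogether
\[ \mathcal K(x)\ll q^D(y^*)^{O(1)}(y^*/q^2)^{-\kappa}, \]
which suffices as $\kappa$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:unfold}
We have the absolutely convergent expression
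\[ I(s)=2^{-n}\sum_{t\in\mathcal T}\int_{A^+}\int_{[N]}\mathcal K(\xi at)\,E(\xi at,s)\,\delta(a)^{-1}\dd\xi\dd a . \]
\end{proposition}
\begin{proof}
Unfold by Lemma \ref{lem:unipotent} and apply \eqref{eq:iwasawa}. The product $K_BE$ is right invariant under $\Or(n)$ and under $K_p$ for $p\nmid q$. By \eqref{eq:equivariance} it is also invariant under $K(q)$. By Lemma \ref{lem:support}, the variable $k_q$ runs over the disjoint sets $N(\Z_q)tK(q)$ with $t\in\mathcal T$. Each has volume $q^D[K_q:K(q)]^{-1}$, and the factor in $N(\Z_q)$ is absorbed into $\xi$. Lemma \ref{lem:decay} and the moderate growth of $E$ give absolute convergence, which justifies the unfolding.
\end{proof}

\subsection{Averaging over the unipotent radical}
\begin{lemma}\label{lem:orbits}
Let $d$ be a diagonal sign matrix with $d\,\theta(d)=1$, and let $F\in C_c^\infty(N(\A))$. Suppose that $F(u)=0$ unless the superdiagonal entries of $\Nm(ud)$ are units at $q$. Then
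\[ \int_{[N]}\sum_{u\in N(\Q)}F\big(\xi^{-1}ud\,\theta(\xi)d^{-1}\big)\dd\xi=\sum_\ell\int_{N(\A)}F(u)\,\psi\Big(\sum_i\ell_iu_i\Big)\dd u, \]
where $\ell$ runs over the vectors in $\Q^{n-1}$ with $\ell_{n-i}=d_id_{i+1}\ell_i$.
\end{lemma}
\begin{proof}
Let $r(u)$ be the superdiagonal of $\Nm(ud)$, that is,
\[ r_i(u)=u_i+d_id_{i+1}u_{n-i}. \]
The map $r$ is a homomorphism from $N$ onto a vector group of dimension $\rho$. It is invariant under the action $u\mapsto\xi^{-1}ud\,\theta(\xi)d^{-1}$ of $N$. By hypothesis, $F$ vanishes on the adelic points of every rational fibre on which some $r_i$ is zero.

We claim that each of the other fibres is a single orbit. Let $u$ lie in such a fibre, and put $\gamma=ud$ and $L=\log\Nm\gamma$. Then $L$ is regular nilpotent. The stabilizer $N_u$ is the group of fixed points in $N$ of $\iota=\Ad(\gamma)\circ\theta$. Since $\iota^2=\Ad(\Nm\gamma)$, its Lie algebra is contained in the span of $L,\dots,L^{n-1}$. The differential of $\iota$ fixes $L$ and is the negative of an anti-automorphism of the matrix algebra. So it multiplies $L^j$ by $(-1)^{j-1}$, and $\dim N_u=\rho$. The orbit thus has the same dimension as the fibre. Orbits of unipotent groups on affine varieties are closed, and the fibre is irreducible. The claim follows.

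As $N_u$ is unipotent, the quotient map $N\to N_u\backslash N$ has a section over $\Q$. So the action is also transitive on rational points and on adelic points. The invariant volume forms on the orbit and on the fibre differ by a rational constant, and $N_u(\Q)\backslash N_u(\A)$ has volume $1$. The left hand side is therefore
\[ \sum_{u\in(\ker r\backslash N)(\Q)}\int_{(\ker r)(\A)}F(u'u)\dd u' . \]
Poisson summation on the vector group $\ker r\backslash N$ gives the result.
\end{proof}

\begin{proposition}\label{prop:average}
Let $t\in\mathcal T$, $d=d(t)$ and $a\in A^+$. Then
\begin{equation}\label{eq:average}
 \int_{[N]}\mathcal K(\xi at)\dd\xi=\delta(a)\sum_m e(t,m)\,\mathcal F\Big(a^{-1}\theta(a);\frac{m_1y_1}{q^2},\dots,\frac{m_{n-1}y_{n-1}}{q^2}\Big),
\end{equation}
where $m$ runs over the vectors in $\Z^{n-1}$ with
\begin{equation}\label{eq:m}
 m_{n-i}=d_id_{i+1}m_i,\qquad m_it_i\equiv t_{i+1}\pmod q .
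\end{equation}
Here $|e(t,m)|=1$, and $e(t,m)=1$ if $t$ is a sign matrix and $m_i=t_it_{i+1}$. Moreover,
\begin{equation}\label{eq:L1}
 \int_{[N]}|\mathcal K(\xi at)|\dd\xi\ll\delta(a)\prod_{i=1}^\rho\Big(1+\frac q{y_i}\Big).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:support}, only $\gamma\in N(\Q)d$ contribute. Apply Lemma \ref{lem:orbits} to
\[ F(u)=q^D[K_q:K(q)]^{-1}f\big((at)^{-1}ud\,\theta(at)\big). \]
Its hypothesis holds by Lemma \ref{lem:u0}. Each Fourier integral is a product of local ones.

At $p\nmid q$ the local integral is $1$ if $\ell\in\Z_p^{n-1}$, and $0$ otherwise. At $q$ the argument of $f_q$ is $t^{-1}ut$. By \eqref{eq:fN}, the local integral is
\[ q^D\int_{(N\cap K(q))u_0}\psi_q\Big(\sum_i\big(\ell_it_i/t_{i+1}-q^{-2}\big)u_i\Big)\dd u . \]
The domain has volume $q^{-D}$. So the product of the finite factors vanishes unless $\ell=m/q^2$ with $m$ as in \eqref{eq:m}. In that case it is a number $e(t,m)$ with the stated properties. At the real place, replacing $u$ by $aua^{-1}$ gives $\delta(a)\mathcal F(a^{-1}\theta(a);(\ell_iy_i)_i)$. This proves \eqref{eq:average}.

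For \eqref{eq:L1}, replace $f_q$ by $|f_q|$, and $f_\infty$ by a smooth compactly supported majorant of $|f_\infty|$. The frequencies now lie in $q^{-1}\Z^{n-1}$ and are determined by $\ell_1,\dots,\ell_\rho$. Each contributes $\ll\delta(a)\prod_{i\leq\rho}(1+|\ell_i|y_i)^{-2}$. Summing gives the bound.
\end{proof}

\subsection{The Eisenstein series}
Write $E=E_0+E_1$, where $E_0$ is the contribution of the vectors $v\in\Q e_n$, and $E_1$ is that of the other vectors. Both parts are left $N(\Q)$-invariant. Since $n\sigma>1$,
\begin{equation}\label{eq:E0}
 E_0(\xi at,s)=\tfrac12\,\Gamma_\R(ns)\,a_n^{-ns}\sum_{\substack{c\in\Z\\ ct_n\equiv1\ (q)}}\Phi_q(ct_ne_n)\,|c|^{-ns}.
\end{equation}

\begin{lemma}\label{lem:E1}
There is a constant $c_*>0$, depending only on $n$ and $f_\infty$, such that for $a\in A^+$ and $t\in\mathcal T$,
\[ E_1(\xi at,s)\ll a_n^{-n\sigma}\,q^{n-2n\sigma+\eps}\,y_{n-1}^{1-n}\,e^{-c_*y_{n-1}/q}. \]
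\end{lemma}
\begin{proof}
As before, let $x=\xi at$ with $\xi$ integral at the finite places and bounded at the real place. Put $Y=y_{n-1}$ and $S=(\lambda qa_n)^{-1}$. The constant $c_*$ may decrease from line to line.

The vectors that contribute are $v=(qv',v_n)$, where $v'\in\Z^{n-1}\smallsetminus\{0\}$ and $v_nt_n\equiv1\pmod q$. Replacing $v_n$ by $v_n+q$ multiplies the finite part of $\Phi(\lambda vx)$ by $\psi_q(-t_n\beta_n/q)$. This is a primitive $q$-th root of unity, say $e^{2\pi i\alpha}$. In particular $\mathrm{dist}(\alpha,\Z)\geq1/q$.

Since $x_\infty$ is upper triangular, only the last coordinate of $vx_\infty$ depends on $v_n$. For fixed $v'$, the sum over $v_n$ therefore produces, up to a phase, the factor
\[ \sum_{j\in\Z}e^{2\pi i\alpha j}e^{-\pi(j+\alpha')^2/S^2}\ll(1+S)\,e^{-S^2/q^2} \]
for some $\alpha'\in\R$. This bound is trivial for $S\leq1$, and follows from Poisson summation for $S\geq1$.

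The inequalities $y_i\geq c_0$ imply that $a^{-1}\xi_\infty a$ is bounded, and that $a_i\gg a_{n-1}$ for $i<n$. Hence the first $n-1$ coordinates of $\lambda vx_\infty$ have norm $\gg\|v'\|Y/S$. The sum of their Gaussian over $v'\neq0$ is $\ll(S/Y)^{n-1}e^{-c_*Y^2/S^2}$. Using $1+S\ll S(1+Y/S)$, we obtain
\[ E_1(x,s)\ll(qa_n)^{-n\sigma}\,Y^{1-n}\int_0^\infty S^{n(1-\sigma)}e^{-S^2/q^2-c_*Y^2/S^2}\frac{\mathrm{d}S}S . \]
By the inequality of arithmetic and geometric means, $S^2/q^2+c_*Y^2/S^2\gg Y/q$. Apply this to half of the exponent. Since $Y\gg1$ and $\sigma\leq1$, the integral is $\ll q^{n(1-\sigma)+\eps}e^{-c_*Y/q}$.
\end{proof}

\section{The first moment}\label{sec:moment}

\subsection{The two contributions}
Insert $E=E_0+E_1$ into Proposition \ref{prop:unfold}, and write accordingly $I(s)=I_0(s)+I_1(s)$.

\begin{proposition}\label{prop:I0}
We have $I_0(s)=\frac12\,q^{n(n-1)s}\big(\mathcal M_\infty(s)+O(q^{-n\sigma/2+\eps})\big)$.
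\end{proposition}
\begin{proof}
The function $E_0(\xi at,s)$ does not depend on $\xi$. By \eqref{eq:average} and \eqref{eq:E0},
\[ I_0(s)=2^{-n-1}\Gamma_\R(ns)\sum_{t,m,c}e(t,m)\,\Phi_q(ct_ne_n)\,|c|^{-ns}\int_{y_i\geq c_0}\mathcal F\big(a^{-1}\theta(a);(m_iy_i/q^2)_i\big)\,a_n^{-ns}\dd a . \]
The congruences on $m$ and $c$ show that the pair $(m,c)$ determines $t$, and that $c$ and the $m_i$ are nonzero. They also give $t_n\equiv t_1\prod_im_i$. Together with $t_1t_n=d_1$ and $ct_n\equiv1$, this yields
\[ z:=c^2\prod_{i=1}^{n-1}|m_i|\equiv\pm1\pmod q . \]
Since $|m_i|=|m_{n-i}|$, the element of $A$ with consecutive ratios $q^2/|m_i|$ is fixed by $\theta$. Translate $a$ by this element, and recall that $\mathcal F$ is even in each $\eta_i$. Apart from its two phases, the term indexed by $(t,m,c)$ becomes
\[ q^{n(n-1)s}\,z^{-ns/2}\,J_m,\qquad J_m:=\int_{y_i\geq c_0|m_i|/q^2}\mathcal F(a^{-1}\theta(a);y)\,a_n^{-ns}\dd a . \]
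By \eqref{eq:balanced}, the integrand is $\ll\prod_iy_i^{n\sigma/2}(1+y_i)^{-\kappa}$. Hence $J_m\ll\prod_i(1+|m_i|/q^2)^{-\kappa}$.

The terms with $z=1$ are those with $c=\pm1$ and all $m_i=\pm1$. They correspond bijectively to the $2^n$ sign matrices $t$, and their phases are $1$. In these terms, extending $J_m$ to all of $A$ costs $O(q^{-n\sigma})$. By Lemma \ref{lem:real}, they give the main term.

It remains to prove that
\[ \sum_{(m,c):\ z>1}z^{-n\sigma/2}\prod_i(1+|m_i|/q^2)^{-\kappa}\ll q^{-n\sigma/2+\eps}. \]
Note that $n\sigma\geq\frac32$, and that $n\sigma\geq2$ if $n$ is even. The terms with some $|m_i|>q^3$ are negligible. Because $|m_i|=|m_{n-i}|$, the sum of $\prod_i|m_i|^{-n\sigma/2}$ over the remaining $m$ is $\ll\log q$. The terms with $|c|>q^3$ therefore contribute $\ll q^{3(1-n\sigma)+\eps}\leq q^{-n\sigma+\eps}$.

In the remaining terms we have $q-1\leq z\leq q^{3n+3}$, and each value of $z$ occurs $O(q^\eps)$ times. Suppose that $n$ is even. Then $n\sigma/2\geq1$ and $z$ lies in two classes modulo $q$, so the bound follows. Suppose that $n$ is odd. Then $z=z_1^2$, where the integer $z_1\geq\sqrt{q-1}$ lies in $O(q^\eps)$ classes modulo $q$. Since $n\sigma>1$, we get $\sum z_1^{-n\sigma}\ll q^{-n\sigma/2+\eps}$.
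\end{proof}

\begin{proposition}\label{prop:I1}
We have $I_1(s)\ll q^{n(n-1)\sigma-n\sigma/2+\eps}$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:decay} and \ref{lem:E1}, the region $\max_iy_i>q^{2+\eps}$ is negligible. The rest of $A^+$ has volume $\ll q^\eps$. On it, \eqref{eq:balanced} gives
\[ a_n^{-n\sigma}\asymp q^{n(n-1)\sigma}\prod_{i=1}^{n-1}(y_i/q^2)^{n\sigma/2}. \]
Combining \eqref{eq:countT}, \eqref{eq:L1} and Lemma \ref{lem:E1}, we find that $q^{-n(n-1)\sigma}I_1(s)$ is, up to a negligible error,
\[ \ll q^{\rho+n-2n\sigma+\eps}\,\sup_a\left\{y_{n-1}^{1-n}e^{-c_*y_{n-1}/q}\prod_{i=1}^\rho\Big(1+\frac q{y_i}\Big)\prod_{i=1}^{n-1}\Big(\frac{y_i}{q^2}\Big)^{n\sigma/2}\right\}. \]
Since $n\geq3$, we have $1\leq\rho<n-1$. Put $Y=y_{n-1}\asymp y_1$. The factors involving $y_1$ or $y_{n-1}$ are together
\[ \ll Y^{1-n}\cdot\frac qY\cdot\Big(\frac Y{q^2}\Big)^{n\sigma}\ll q^{1-2n\sigma}. \]
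Each of the other indices contributes at most $(1+q/y_i)(y_i/q^2)^{n\sigma/2}$. This is $\ll q^\eps$, because $n\sigma/2\geq\frac12$ and $c_0\leq y_i\leq q^{2+\eps}$.

The total exponent is thus $\rho+n+1-4n\sigma+\eps$. For $n\geq3$ we have $\rho+1\leq\frac34n$. Hence $\rho+n+1\leq\frac72n\sigma$, and the exponent is at most $-n\sigma/2+\eps$.
\end{proof}

\subsection{The asymptotic formula}
\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $h$ be a symmetric Paley--Wiener function. For every admissible pair $(q,P)$ with $q$ sufficiently large, and every $s$ with $\frac12\leq\sigma\leq1$,
\[ \sum_{\pi\in\Fam(q,P)}h(\nu_\pi)\,\frac{\Lambda(s,\pi\times\pi)}{R(\pi)}=\frac n2\,q^{n^2}\left(\int h(\nu)\prod_{i,j}\Gamma_\R(s+\nu_i+\nu_j)\dd\mu(\nu)+O\big(q^{-n\sigma/2+\eps}\big)\right). \]
The lower bound on $q$ and the implied constant depend only on $n$, $h$ and $\eps$.
\end{theorem}
\begin{proof}
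Combine Propositions \ref{prop:spectral}, \ref{prop:I0} and \ref{prop:I1}.
\end{proof}

\subsection{Non-vanishing}
We need three further known facts about a cuspidal representation $\pi$ of $G(\A)$, with analytic conductor $\mathfrak C(\pi)$.
\begin{enumerate}
 \item[(a)] If $\pi$ is not selfdual, then $\Lambda(s,\pi,\Sym^2)$ and $\Lambda(s,\pi,\wedge^2)$ are entire \cite{Ki99,Gr11}. Recall that $\pi$ is trivial on $Z_+$.
 \item[(b)] We have $L(1+\eps,\pi\times\pi^\vee)\ll\mathfrak C(\pi)^\eps$ by \cite{Li10}, and $L(1,\pi,\Ad)\gg\mathfrak C(\pi)^{-O(1)}$ by \cite{Br06}.
 \item[(c)] The number of $\pi$ with $\mathfrak C(\pi)\leq X$ is $\ll X^{O(1)}$ \cite{BTZ22}.
\end{enumerate}

\begin{corollary}\label{cor:nonvanishing}
Let $n\geq3$ and $\eps>0$, and fix $s$ with $0\leq\sigma\leq1$. Let $\Fam^*(q,P)$ be the set of $\pi\in\Fam(q,P)$ such that $\|\nu_\pi\|\leq q^\eps$ and
\[ L(s,\pi,\Sym^2)\neq0,\qquad L(s,\pi,\wedge^2)\neq0 . \]
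Then, for every admissible pair with $q$ sufficiently large in terms of $n$, $s$ and $\eps$,
\[ \sum_{\pi\in\Fam^*(q,P)}\frac1{L(1,\pi,\Ad)}\gg_{n,s,\eps}q^{n^2\max(\sigma,1-\sigma)-\eps}. \]
In particular, there are infinitely many cuspidal representations of $\GL(n)$ whose symmetric and exterior square $L$-functions are both nonzero at $s$.
\end{corollary}
\begin{proof}
Assume first that $\sigma\geq\frac12$. Take
\[ h(\nu)=h_0(\nu)\prod_{i,j}(s+\nu_i+\nu_j)(1-s-\nu_i-\nu_j). \]
By Lemma \ref{lem:real}, $\mathcal M_\infty(s)$ is the integral of $h_0$ against a nonzero symmetric tempered measure. Paley--Wiener functions are dense in the Schwartz space. So we can choose a symmetric Paley--Wiener function $h_0$ with $\mathcal M_\infty(s)\neq0$. Theorem \ref{thm:main} then gives $|\mathcal M(s)|\gg q^{n^2}$.

Suppose that $\pi$ gives a nonzero term of $\mathcal M(s)$. Then $h(\nu_\pi)\neq0$. Since the entries of $\nu_\pi$ have real part less than $\frac12$ in absolute value, the gamma factors of $\Lambda(s,\pi\times\pi)$ and of $\Lambda(1-s,\pi^\vee\times\pi^\vee)$ are finite. Using the functional equation, we get
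\begin{equation}\label{eq:nonzero}
 L(s,\pi\times\pi)\neq0,\qquad L(1-s,\pi^\vee\times\pi^\vee)\neq0 .
\end{equation}
By Proposition \ref{prop:type}, $\pi$ is not selfdual. So (a) shows that, in each of these two products, both the symmetric and the exterior square are finite and nonzero.

Next we bound a single term. For $p\mid q$, the representation $\pi_p$ has a vector fixed by $K(q^2)$, so its depth is at most $2v_p(q)-1$. The slopes of its Langlands parameter, and hence those of the tensor square, obey the same bound. The conductors of $\pi$ and $\pi\times\pi$ are therefore at most $q^{2n}$ and $q^{2n^2}$.

Outside $q$ we have $|W_v\circ\theta|=|W_v|$. Comparing local zeta integrals shows that $|\Lambda(\cdot,\pi\times\pi)|$ is at most $\Lambda^{(q)}(1+\eps,\pi\times\pi^\vee)$ on the line of real part $1+\eps$. The same holds for $\pi^\vee$. By \eqref{eq:RS}, the function $\Lambda(\cdot,\pi\times\pi)$ is entire and bounded in vertical strips. The functional equation and the three lines theorem now give
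\[ |\Lambda(s,\pi\times\pi)|\leq q^{n^2(1+\eps-\sigma)}\Lambda^{(q)}(1+\eps,\pi\times\pi^\vee). \]
By Stirling's formula and (b),
\[ \left|h(\nu_\pi)\frac{\Lambda(s,\pi\times\pi)}{R(\pi)}\right|\ll\frac{q^{n^2(1-\sigma)+\eps}}{(1+\|\nu_\pi\|)^{\kappa}\,L(1,\pi,\Ad)} . \]
By (b) and (c), the terms with $\|\nu_\pi\|>q^\eps$ contribute $O(1)$ in total. Comparing with $|\mathcal M(s)|\gg q^{n^2}$ proves the assertion.

If $\sigma<\frac12$, apply this argument to $1-s$ and $\Fam(q,P^-)$. Then pass to contragredients, using the second half of \eqref{eq:nonzero}.
\end{proof}

\begin{remark}\label{rem:limits}
For a prime $q$ there are $(\frac1n+o(1))q^n$ admissible polynomials modulo $q$, and their families are disjoint by Proposition \ref{prop:type}. So there are $\gg q^n$ representations, of analytic conductor at most $q^{2n+\eps}$, for which both $L$-values are nonzero. This count involves no weights.

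At the centre, the weighted bound of Corollary \ref{cor:nonvanishing} is $q^{n^2/2-\eps}$, about the square root of the scale $q^{n^2}$ of the moment. It would give the same bound for $|\Fam^*(q,P)|$ under the expected estimate $L(1,\pi,\Ad)\gg q^{-\eps}$, which we do not assume. To reach a positive proportion by mollification one would need a second moment, which we have not obtained.
\end{remark}

\end{document}
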